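\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ui}{\mathrm i}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jv}{\langle v\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{Fluid eigenvalues for the Landau--Coulomb and non-cutoff Boltzmann operators: a spectral method without spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the theorem of Ellis and Pinsky for the linearized Landau operator with Coulomb potential, and more generally for the Landau and non-cutoff Boltzmann operators in the range $-4s\le\gamma<-2s$. This range contains every inverse power law for which there is no spectral gap. At small spatial frequency the five fluid eigenvalues exist, although they lie in the interior of the spectrum, and they describe the semigroup up to an exponentially small remainder. We follow the penalization scheme used by Dechicha and Puel for Fokker--Planck operators with heavy tails. Here the penalized operator must be inverted inside its own spectrum, and we do this by a complex Galilean translation. As a consequence, for data with a small Gaussian weight, every non-zero Fourier mode of the linearized equation decays exponentially in time, where only stretched exponential rates were known.
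\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting of the problem}
The subject of this paper is the linearized kinetic equation
\begin{equation}\label{kin}
\partial_tf+v\cdot\nabla_xf+\nu Lf=0,\qquad t\ge0,\quad x\in\RR^3\text{ or }\mathbb T^3,\quad v\in\RR^3 .
\end{equation}
It governs a small perturbation $\mu+Mf$ of the Maxwellian $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, where $M=\sqrt\mu$ and $\nu>0$ is the collision frequency. The collision operator is given in weak form by
\begin{equation}\label{defL}
\int (Lf)\,g\ud v=\cE(f,g):=\int\cD(f,M)\cdot\cD(g,M)\ud\varpi,\qquad \cD(f,G):=\mathsf d(f\otimes G+G\otimes f),
\end{equation}
with $(f\otimes G)(v,v_*)=f(v)G(v_*)$. We consider two cases.

\medskip
\noindent\textbf{(B)} \emph{Boltzmann operator without cutoff}, $0<s<1$ and $\gamma>-3$:
$$\mathsf dH=H(v',v_*')-H(v,v_*),\qquad \ud\varpi=\tfrac14|v-v_*|^\gamma b(\cos\theta)\ud\sigma\ud v\ud v_* .$$
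Here $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$ with $\sigma\in\mathbb S^2$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. The function $b(\cos\theta)$ is comparable to $\theta^{-2-2s}$ on $(0,\frac\pi2]$ and vanishes elsewhere.

\medskip
\noindent\textbf{(L)} \emph{Landau operator}, $s=1$ and $\gamma\ge-3$:
$$\mathsf dH=\Big(I-\frac{(v-v_*)\otimes(v-v_*)}{|v-v_*|^2}\Big)(\nabla_v-\nabla_{v_*})H,\qquad \ud\varpi=\tfrac12|v-v_*|^{\gamma+2}\ud v\ud v_* .$$

A repulsive potential $r^{-p}$ corresponds to $s=1/p$ and $\gamma=1-4s$. The Coulomb potential is case (L) with $\gamma=-3$. After a Fourier transform in $x$ and a rotation in $v$, equation \eqref{kin} becomes $\partial_t\hat f+\nu\cL_\eta\hat f=0$, where
$$\cL_\eta:=L+\ui\eta v_1,\qquad \eta:=|\xi|/\nu .$$

The kernel of $L$ has dimension five. For hard potentials with cutoff, Ellis and Pinsky \cite{EP} proved that it gives rise, for small $\eta$, to five eigenvalues of $\cL_\eta$: two sound modes, one heat mode and two shear modes. Their expansions contain the sound speed and the Navier--Stokes coefficients, and the rest of the semigroup decays faster. The theorem has since been extended to the Landau and non-cutoff Boltzmann operators having a spectral gap; see Degond and Lemou \cite{DL}, Yang and Yu \cite{YY1}, and the unified treatment of Gervais and Lods \cite{GL}. A gap exists exactly when $\gamma+2s\ge0$ \cite{DL,GS2}. This leaves out the potentials with $1\le p<2$, and in particular the collision operator of plasma physics.

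Without a gap, the spectral approach goes back to Ukai and Asano \cite{UA} for cutoff soft potentials. It was pursued by Deng \cite{Deng}, and by Yang and Yu \cite{YY2} for the Coulomb potential; see \cite{CC} for the use of such estimates in hydrodynamic limits. This approach studies the resolvent up to the imaginary axis and gives algebraic decay rates. The fluid eigenvalues, if they exist, are on the other side of that axis. To the best of our knowledge their existence has remained open.

The same obstacle appears in the decay of a single Fourier mode. Since Caflisch \cite{Caf} and Strain and Guo \cite{SG}, Gaussian weights are known to give stretched exponential rates. For the Coulomb potential on the torus with $\nu\ll1$, Chaturvedi, Luk and Nguyen \cite{CLN} proved that the non-zero modes are bounded by
$$\min\big\{e^{-c(\nu^{1/3}t)^{1/3}},\ e^{-c(\nu t)^{2/3}}\big\}.$$
Bedrossian, Coti Zelati and Dolce \cite{BCD} improved the first expression to $e^{-c(\nu^{1/3}t)^{2/5}}$ and treated the Boltzmann operator. Both papers deal with nonlinear equations, but these rates are already those of their linear estimates. Exponential decay has been obtained when fast particles leave through a boundary \cite{DD}, a mechanism that is absent here.

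For a different gapless model, the Fokker--Planck operator with a heavy tail equilibrium, Dechicha and Puel \cite{DP} constructed a true eigenvalue by a method that they trace to Koch \cite{Koch}. They add a finite rank term to the eigenvalue equation, use the transport term to solve the resulting \emph{penalized equation} for all spectral parameters in an $\eta$-dependent window, and then adjust the parameter so that the added term disappears. Bouin and Mouhot \cite{BM} had instead restored a gap by inserting a weight in the eigenvalue problem. We use the scheme of \cite{DP} to solve the unmodified problem $\cL_\eta\phi=\lambda\phi$ under the assumption
\begin{equation}\label{range}
-4s\le\gamma<-2s .
\end{equation}
Since $\gamma+4s=1$ for inverse power laws, this covers all those that were missing.

\subsection{Setting of the result}
\noindent\textbf{Notations.} We write $\|\cdot\|$ for the norm of $L^2=L^2(\RR^3;\CC)$ and $(f,g)=\int fg\ud v$ for the \emph{bilinear} pairing. For $\delta\ge0$ we set
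$$w_\delta=e^{\delta|v|^2},\qquad \|f\|_\delta=\|w_\delta f\|,\qquad X_\delta=\{f:\|f\|_\delta<\infty\}.$$
The kernel $\cN$ of $L$ has the orthonormal basis
$$\psi_{\pm1}=\Big(\frac{|v|^2}{\sqrt{30}}\pm\frac{v_1}{\sqrt2}\Big)M,\quad \psi_0=\frac{|v|^2-5}{\sqrt{10}}M,\quad\psi_2=v_2M,\quad\psi_3=v_3M,$$
and $Pf=\sum_j(f,\psi_j)\psi_j$ is the projection on $\cN$. One has $P(v_1\psi_j)=\omega_j\psi_j$, where $\omega_{\pm1}=\pm\sqrt{5/3}$ and $\omega_0=\omega_2=\omega_3=0$. Finally,
$$h_j=(v_1-\omega_j)\psi_j,\qquad \alpha=\frac2{2+|\gamma+2s|},\qquad m(\eta)=\min\big(\eta,\eta^{\frac{2s}{1+2s}}\big).$$
The domain of $\cL_\eta$ in $L^2$ is described in Section \ref{s21}.

\subsubsection*{Main results.}
\begin{theorem}[Fluid eigen-solutions without spectral gap]\label{main}
Assume (B) or (L), and \eqref{range}. Let $\delta>0$ be small enough. There are $\eta_0,c_0,C>0$ such that the following holds for $0<\eta\le\eta_0$.
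\begin{enumerate}
\item There are five couples $(\lambda_j,\phi_j)\in\CC\times(D(\cL_\eta)\cap X_\delta)$, $-1\le j\le3$, such that $\cL_\eta\phi_j=\lambda_j\phi_j$ and $(\phi_j,\phi_l)=\mathbf 1_{j=l}$. They satisfy
\begin{equation}\label{expansion}
|\lambda_j-\ui\omega_j\eta-\kappa_j\eta^2|\le C\eta^3,\qquad\|\phi_j-\psi_j\|_\delta\le C\eta,
\end{equation}
where $\kappa_j=(L^{-1}h_j,h_j)>0$.
\item For all $f\in X_\delta$ and $t\ge0$,
\begin{equation}\label{decomp}
\Big\|e^{-t\cL_\eta}f-\sum_{j=-1}^3e^{-\lambda_jt}(f,\phi_j)\phi_j\Big\|\le Ce^{-c_0(\eta t+t^\alpha)}\|f\|_\delta .
\end{equation}
\item Every eigenfunction or generalized eigenfunction of $\cL_\eta$ in $L^2$ whose eigenvalue satisfies $\Re\lambda\le c_0\eta$ is a linear combination of the $\phi_j$.
\item The whole strip $\{0\le\Re\lambda\le c_0\eta\}$ lies in the spectrum of $\cL_\eta$ on $L^2$. In particular the $\lambda_j$ are interior points of the spectrum.
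\end{enumerate}
\end{theorem}

\begin{theorem}[Exponential decay of the non-zero modes]\label{main2}
Assume (B) or (L), and \eqref{range}. For every $\delta>0$ there are $c,C>0$ such that, for all $\eta>0$, $t\ge0$ and $f\in X_\delta$,
\begin{equation}\label{decay}
\|e^{-t\cL_\eta}f\|\le C\exp\Big(-c\min\big(\eta^2,\eta^{\frac{2s}{1+2s}}\big)\,t\Big)\|f\|_\delta .
\end{equation}
Consequently, let $f$ solve \eqref{kin} on $\mathbb T^3=(\RR/2\pi\mathbb Z)^3$ with $0<\nu\le1$, and let $\langle f\rangle_x$ be its average in $x$. Then
\begin{equation}\label{torus}
\|f(t)-\langle f(t)\rangle_x\|_{L^2_{x,v}}\le C\exp\big(-c\,\nu^{\frac1{1+2s}}\,t\big)\,\|w_\delta f(0)\|_{L^2_{x,v}} .
\end{equation}
\end{theorem}

\begin{remark}
For the Coulomb potential the rate in \eqref{torus} is $e^{-c\nu^{1/3}t}$, and no regularity of the data is required. By Theorem \ref{main}, the rate $\eta^2$ in \eqref{decay} is sharp and the estimate is false for $\delta=0$. Section \ref{s42} shows that the rate $\eta^{2s/(1+2s)}$ is sharp too, and that some lower bound on $\gamma$ is necessary. We do not know whether $-4s$ is the exact threshold. All our results concern the linearized equation.
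\end{remark}

\subsubsection*{Ideas of the proof and outline of the paper.}
Given $\psi\in\cN$, we consider as in \cite{DP} the penalized equation
\begin{equation}\label{pen}
\cL_\eta\phi=\lambda\phi-P(\phi-\psi),\qquad\text{that is,}\qquad(\cL_\eta+P-\lambda)\phi=\psi .
\end{equation}
A non-zero solution is an eigenfunction when it satisfies the \emph{constraint} $P\phi=\psi$. For $\Re\lambda\le0$, the operator $\cL_\eta+P$ is also the one used in \cite{UA,Deng}. We need $\Re\lambda>0$.

In \cite{DP} the diffusion is uniformly elliptic, and the transport term opens a window of size $\eta^{2/3}$ where the Lax--Milgram theorem applies. Here the diffusion degenerates at large velocities and there is no such window in $L^2$. We obtain one for data in $X_\delta$ by proving that $e^{-t(\cL_\eta+P)}$ decays exponentially from $X_\delta$ to $L^2$. The proof combines three facts.

First, collisions conserve energy, so the penalized operator stays coercive after conjugation by a small Gaussian weight. Velocities larger than $R$ therefore contribute $e^{-\delta R^2}$, as in \cite{Caf,SG}. Second, collisions are Galilean invariant, so it stays coercive after a small \emph{imaginary} translation of $v_1$. It follows that the frequency dual to $v_1$ travels at speed $\eta$, up to exponentially small errors. This device is borrowed from the theory of Schr\"odinger operators \cite{CT,AH} and is akin to Landau's deformation of contour. Third, frequencies of size $\eta t$ are damped in $\{|v|\le R\}$ at rate $(\eta t)^{2s}R^\gamma$. When $R^2$ is proportional to $t$, this rate stays bounded below precisely if $\gamma+4s\ge0$.

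Section 2 carries this out and solves \eqref{pen}. Section 3 solves the constraint and proves Theorem \ref{main}. Section 4 proves Theorem \ref{main2}. Constants, including those in $\lesssim$ and $\simeq$, may depend on the collision kernel and on the weights, but not on $t$, $\lambda$ or $\eta$ unless we say so.

\section{Solutions of the penalized equation}
We first define the operators. We then study two conjugations, and use them to invert $\cL_\eta+P-\lambda$ beyond the imaginary axis.

\subsection{Coercivity and definition of the operator}\label{s21}
The bilinear form of $L+P$ and the associated norm are
$$q(f,g)=\cE(f,g)+\sum_j(f,\psi_j)(g,\psi_j),\qquad\tn f^2=q(f,\bar f).$$
Note that $\cE(f,\bar f)=\tn{f-Pf}^2$. The next lemma collects the known estimates on $L$ that we use.

\begin{lemma}[Coercivity \cite{AMUXY,GS,DL,Guo}]\label{known}
For $\rho>0$ let $J_\rho(f)=\int e^{-\rho|v_*|^2}|\mathsf d(f\otimes1)|^2\ud\varpi$. For every $\rho>0$ and every Schwartz function $f$,
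\begin{gather}
\tn f^2\simeq J_\rho(f)+\|\jv^{\frac\gamma2+s}f\|^2,\label{K1}\\
\|\jv^{\frac\gamma2}f\|_{H^s}\lesssim\tn f\lesssim\|\jv^{\frac\gamma2+s}f\|_{H^s},\label{K2}
\end{gather}
where the constants in \eqref{K1} depend on $\rho$.
\end{lemma}

In case (B) with $\rho=\frac12$, see \cite[Propositions 2.1, 2.2 and Section 2.1]{AMUXY}. By \cite[Theorems 1, 2 and Section 1.3]{GS}, the right side of \eqref{K1} is equivalent, for every $\rho$, to the square of one and the same norm $N^{s,\gamma}$. In case (L), $J_\rho(f)=\int\sigma_\rho\nabla f\cdot\nabla\bar f\ud v$, where the matrix $\sigma_\rho(v)$ has eigenvalues $\simeq\jv^\gamma$ along $v$ and $\simeq\jv^{\gamma+2}$ on $v^\perp$, and \eqref{K1} is the estimate of \cite{DL,Guo}. These references bound $\cE(f,\bar f)$ from below by the norm of $f-Pf$. The term $\|Pf\|^2$ in $\tn f^2$ controls the remaining finite dimensional part.

\begin{lemma}\label{bilinear}
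Let $[G]=\sup_ve^{|v|^2/8}(|G|+|\nabla G|)$. For $f\in C_c^\infty$ and smooth complex functions $G$ and $\chi$,
$$\|\cD(f,G)\|_{L^2(\mathrm d\varpi)}+|(f,G)|\lesssim[G]\,\tn f,\qquad\tn{\chi f}\lesssim\|\chi\|_{W^{1,\infty}}\tn f .$$
\end{lemma}
\begin{proof}
The bound on $(f,G)$ follows from \eqref{K1}. Since $\gamma+2s>-3$, we have for $\rho>0$
\begin{equation}\label{conv}
\int|v-v_*|^{\gamma+2s}e^{-\rho|v_*|^2}\ud v_*\lesssim\jv^{\gamma+2s}.
\end{equation}
Exchanging the two particles shows that $\mathsf d(f\otimes G)$ and $\mathsf d(G\otimes f)$ have the same norm. In case (L), both claims follow from the Leibniz rule, \eqref{conv} and \eqref{K1} with $\rho=\frac14$.

In case (B), $|v'-v|=|v'_*-v_*|=|v-v_*|\sin\frac\theta2$, and hence
\begin{equation}\label{ang}
\int_{\mathbb S^2}b(\cos\theta)\min(1,|v'-v|^2)\ud\sigma\lesssim|v-v_*|^{2s}.
\end{equation}
The exchange of pre- and post-collisional velocities preserves $\varpi$ and $|\mathsf d(f\otimes G)|$. It is thus enough to integrate over $\{|v_*'|\ge|v_*|\}$. On this set,
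\begin{align*}
|\mathsf d(f\otimes G)|&\le|G(v_*')|\,|f(v')-f(v)|+|f(v)|\,|G(v_*')-G(v_*)|\\
&\lesssim[G]\Big(e^{-|v_*|^2/8}|f(v')-f(v)|+e^{-|v_*|^2/10}\min(1,|v'-v|)\,|f(v)|\Big).
\end{align*}
We square, integrate, and use \eqref{ang}, \eqref{conv} and \eqref{K1}. The second claim follows in the same way from
$$|(\chi f)(v')-(\chi f)(v)|\lesssim\|\chi\|_{W^{1,\infty}}\big(|f(v')-f(v)|+\min(1,|v'-v|)\,|f(v)|\big).\qedhere$$
\end{proof}

Let $\cV$ be the completion of $C_c^\infty$ for the norm $(\|f\|^2+\tn f^2)^{1/2}$. By \eqref{K1} and \eqref{K2}, $H^1\subset\cV\subset L^2$, and the estimates above extend to $\cV$. Fix a real function $\chi\in C_c^\infty(\{|v|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball, and put $\chi_R=\chi(\cdot/R)$. By Lemma \ref{bilinear} and density, $\chi_nf\to f$ in $\cV$ for every $f\in\cV$.

\begin{lemma}\label{gen}
Let $\eta\ge0$, and let $p$ be a bounded symmetric bilinear form on $\cV$ with $\Re p(f,\bar f)\ge0$ and $\Re p(f,\bar f)+\|f\|^2\gtrsim\tn f^2$. Say that $f\in D(A)$ and $Af=h$ if $f\in\cV$, $h\in L^2$ and
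$$p(f,g)+\ui\eta(v_1f,g)=(h,g)\qquad\text{for all }g\in C_c^\infty .$$
Then $-A$ generates a contraction semigroup on $L^2$, and $(e^{-tA}f,g)=(f,e^{-tA}g)$. Moreover, for every real $\beta\in C^\infty\cap W^{1,\infty}$,
\begin{equation}\label{energy}
\Re(Af,\beta\bar f)=\Re p(f,\beta\bar f),\qquad f\in D(A).
\end{equation}
If $p$ depends holomorphically on a parameter, then so does $e^{-tA}$.
\end{lemma}
\begin{proof}
By density we may test the equation with $\chi_ng$ for any $g\in\cV$. With the test function $\chi_n\beta\bar f$, the transport term is purely imaginary. Letting $n\to\infty$ gives \eqref{energy}, so $A$ is accretive. For $f,g\in D(A)$, test the equation of $f$ with $\chi_ng$ and that of $g$ with $\chi_nf$. The transport terms coincide, and in the limit $(Af,g)=(f,Ag)$.

Let $\tau>0$ and $h\in L^2$. The Lax--Milgram theorem gives $f_n\in\cV$ such that
$$(f_n,g)+\tau p(f_n,g)+\ui\tau\eta(\chi_nv_1f_n,g)=(h,g)\qquad\text{for all }g\in\cV .$$
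The sequence is bounded in $\cV$, and $\|f_n\|\le\|h\|$. Any weak limit solves $(1+\tau A)f=h$. This solution is unique by accretivity, so the whole sequence converges weakly. Thus $A$ is maximal accretive, and $e^{-tA}$ is the strong limit of $(1+\frac tnA)^{-n}$. It is therefore symmetric. Finally, $f_n$ is holomorphic in the parameter, and bounded weak limits of holomorphic functions are holomorphic.
\end{proof}

The choice $p=\cE$ defines $\cL_\eta$, and $p=q$ gives $\cL_\eta+P$. We write
$$U_\eta(t)=e^{-t\cL_\eta},\qquad S_\eta(t)=e^{-t(\cL_\eta+P)} .$$
Since $P$ is bounded, these semigroups are related by
\begin{equation}\label{duhamel}
U_\eta(t)f=S_\eta(t)f+\int_0^tS_\eta(t-t')PU_\eta(t')f\ud t' .
\end{equation}

\subsection{Gaussian weights and complex translations}
Let $k$ be the Fourier variable dual to $v_1$. We denote by $E_N$ the Fourier multiplier $\mathbf 1_{|k|\le N}$, and by $e^{aD}$ the multiplier $e^{ak}$.

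\begin{lemma}[Gaussian weights]\label{weights}
There are $\delta_0\in(0,\frac1{16}]$ and $c>0$ such that, for $0\le\delta\le\delta_0$ and $\eta\ge0$,
\begin{equation}\label{contr}
\|S_\eta(t)f\|_\delta\le\|f\|_\delta .
\end{equation}
Moreover, let $f\in L^2$ and $y(t)=w_\delta^{-1}S_\eta(t)f$. For $N,R\ge1$ and $0\le t_1\le t_2$,
\begin{align}
\|y(t_2)\|&\le e^{-cN^{2s}R^\gamma(t_2-t_1)}\|y(t_1)\|+2\sup_{[t_1,t_2]}\big(\|E_Ny\|+\|\mathbf 1_{|v|\ge R}\,y\|\big),\label{damp1}\\
\|y(t_2)\|&\le e^{-cR^{\gamma+2s}(t_2-t_1)}\|y(t_1)\|+2\sup_{[t_1,t_2]}\|\mathbf 1_{|v|\ge R}\,y\| .\label{damp2}
\end{align}
\end{lemma}

\begin{lemma}[Complex translations]\label{transl}
There is $a\in(0,1]$ such that, for all $\eta,t\ge0$ and all $f\in L^2$ with $e^{aD}f\in L^2$,
\begin{equation}\label{CT}
\|e^{aD}S_\eta(t)f\|\le e^{-a\eta t}\|e^{aD}f\| .
\end{equation}
In particular, for $K,N>0$,
\begin{equation}\label{mix}
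\|E_KS_\eta(t)E_N\|_{L^2\to L^2}\le e^{a(K+N-\eta t)} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{weights}]
\textbf{Step 1: Weighted coercivity.} Write $w=w_\delta$. Conservation of energy gives $\mathsf d((w\otimes w)H)=(w\otimes w)\,\mathsf dH$ in both cases, so that
$$\cD(wf,wG)=(w\otimes w)\,\cD(f,G).$$
Let $u\in C_c^\infty$ and $y=w^{-1}u$. Applying this identity with $w$ and with $w^{-1}$, we find
$$q(u,w^{-2}\bar u)=\int\cD(y,w^{-1}M)\cdot\cD(\bar y,wM)\ud\varpi+\sum_j(y,w\psi_j)(\bar y,w^{-1}\psi_j).$$
For $\delta\le\frac1{16}$ we have $[w^{\pm1}M-M]+[w^{\pm1}\psi_j-\psi_j]\le C\delta$, with $C$ independent of $\delta$. Since $\cD$ is bilinear, Lemma \ref{bilinear} shows that the right side differs from $\tn y^2$ by at most $C\delta\tn y^2$. Hence, if $\delta_0$ is small,
$$\Re q(u,w^{-2}\bar u)\ge\tfrac12\tn{w^{-1}u}^2 .$$
This extends to $u\in\cV$, because $w^{-1}$ and $w^{-2}$ belong to $W^{1,\infty}$. For $f\in D(\cL_\eta)$ and $y=w^{-1}S_\eta(t)f$, identity \eqref{energy} now gives
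\begin{equation}\label{diss}
\frac{\mathrm d}{\mathrm dt}\|y\|^2\le-\tn y^2 .
\end{equation}
By density, $\|w^{-1}S_\eta(t)g\|\le\|w^{-1}g\|$ for all $g\in L^2$. Then $|(S_\eta(t)f,g)|=|(f,S_\eta(t)g)|\le\|f\|_\delta\|w^{-1}g\|$, which proves \eqref{contr}.

\medskip
\noindent\textbf{Step 2: Damping.} We have $\|\chi_R\jv^{-\gamma/2}\|_{W^{1,\infty}}\lesssim R^{-\gamma/2}$, so \eqref{K2} gives $\|\chi_Ry\|_{H^s}\lesssim R^{-\gamma/2}\tn y$. Splitting $y=E_Ny+(1-E_N)(1-\chi_R)y+(1-E_N)\chi_Ry$, we obtain
$$\|y\|\le\|E_Ny\|+\|\mathbf 1_{|v|\ge R}\,y\|+CN^{-s}R^{-\gamma/2}\tn y .$$
If $\epsilon$ denotes the supremum in \eqref{damp1}, then \eqref{diss} yields on $[t_1,t_2]$
$$\frac{\mathrm d}{\mathrm dt}\|y\|^2\le-2cN^{2s}R^\gamma\big(\|y\|^2-2\epsilon^2\big).$$
Integration gives \eqref{damp1} for $f\in D(\cL_\eta)$. All terms of \eqref{damp1} are continuous in $f\in L^2$, so it holds in general. The proof of \eqref{damp2} is the same, starting from $\|y\|\le\|\mathbf 1_{|v|\ge R}\,y\|+CR^{-\gamma/2-s}\tn y$, which follows from \eqref{K1}.
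\end{proof}

\begin{proof}[Proof of Lemma \ref{transl}]
For $\zeta\in\CC$ let $M^\zeta(v)=M(v+\zeta e_1)$, define $\psi_j^\zeta$ likewise, and set
$$q_\zeta(f,g)=\int\cD(f,M^\zeta)\cdot\cD(g,M^\zeta)\ud\varpi+\sum_j(f,\psi_j^\zeta)(g,\psi_j^\zeta).$$
The maps $\zeta\mapsto M^\zeta$ and $\zeta\mapsto\psi_j^\zeta$ are entire for the norm $[\,\cdot\,]$. By Lemma \ref{bilinear}, $q_\zeta$ is a holomorphic family of bounded forms on $\cV$, and
$$|q_\zeta(f,g)-q(f,g)|\lesssim|\zeta|\,\tn f\,\tn g\qquad\text{for }|\zeta|\le2 .$$
Choose $a\in(0,1]$ such that $\Re q_\zeta(f,\bar f)\ge\frac12\tn f^2$ for $|\zeta|<2a$. Let $A_\zeta$ be the operator given by Lemma \ref{gen} with $p=q_\zeta$. Then $e^{-tA_\zeta}$ is a contraction and is holomorphic in this disc.

For real $\zeta$ let $\tau_\zeta f=f(\cdot+\zeta e_1)$, which is the Fourier multiplier $e^{\ui\zeta k}$. A simultaneous translation of $v$ and $v_*$ commutes with $\mathsf d$ and preserves $\varpi$. Hence $q_\zeta(\tau_\zeta f,\tau_\zeta g)=q(f,g)$, and in particular $\tau_\zeta$ preserves $\cV$. Also $\tau_\zeta v_1=(v_1+\zeta)\tau_\zeta$. It follows that $\tau_\zeta(\cL_\eta+P)=(A_\zeta+\ui\eta\zeta)\tau_\zeta$, and so
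$$(E_K\tau_\zeta)\,S_\eta(t)\,E_N=e^{-\ui\eta\zeta t}\,E_K\,e^{-tA_\zeta}\,(\tau_\zeta E_N),\qquad-2a<\zeta<2a .$$
The multipliers $E_K\tau_\zeta$ and $\tau_\zeta E_N$ are entire functions of $\zeta$ with values in bounded operators. The identity therefore holds in the whole disc. At $\zeta=-\ui a$ it gives
$$\|E_Ke^{aD}S_\eta(t)E_Nf\|\le e^{-a\eta t}\|e^{aD}E_Nf\| .$$
This implies \eqref{mix}. Letting $N\to\infty$ and then $K\to\infty$ gives \eqref{CT}.
\end{proof}

\subsection{Inversion beyond the imaginary axis}
The following proposition is the main estimate of the paper. It is the only place where $\gamma+4s\ge0$ is used.

\begin{proposition}[Decay of the penalized semigroup]\label{key}
Let $0\le\delta'<\delta\le\delta_0$. There are $c,C>0$ such that, for all $\eta,t\ge0$ and $f\in X_\delta$,
$$\|S_\eta(t)f\|_{\delta'}\le Ce^{-c(m(\eta)t+t^\alpha)}\|f\|_\delta .$$
\end{proposition}
\begin{proof}
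Write $S=S_\eta$ and $w=w_\delta$. Fix $T>0$ and let $\tau=m(\eta)T$. In Steps 1 and 2 we prove
\begin{equation}\label{3T}
\|S(3T)f\|\le Ce^{-c\tau}\|f\|_\delta .
\end{equation}
As $S$ is a contraction, we may assume $\tau\ge6$. Choose
$$N=\eta T/6\ge\tau/6,\qquad R=\sqrt\tau .$$
Since $m(\eta)^{1+2s}\le\eta^{2s}$ and $\gamma+4s\ge0$,
\begin{equation}\label{choice}
N^{2s}R^\gamma T=6^{-2s}\frac{\eta^{2s}}{m(\eta)^{1+2s}}\,\tau^{1+\frac{\gamma+4s}2}\ge\frac\tau{36}.
\end{equation}

\noindent\textbf{Step 1: Low frequencies are small after time $2T$.} Let $\|g\|=1$, $u(t)=S(t)E_Ng$ and $y=w^{-1}u$. We have $\|u\|\le1$, hence
$$\|\mathbf 1_{|v|\ge R}\,y\|\le e^{-\delta\tau}.$$
For $t\ge T$, \eqref{mix} gives $\|E_{2N}u(t)\|\le e^{-3aN}$. Multiplication by $e^{-\delta v_1^2}$ acts in $k$ as convolution with the Gaussian probability density of variance $2\delta$. The factor $e^{-\delta(v_2^2+v_3^2)}$ is a contraction commuting with $E_N$. By Young's inequality, $\|E_Nw^{-1}(1-E_{2N})\|_{L^2\to L^2}\le2e^{-N^2/(4\delta)}$. Therefore
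$$\|E_Ny(t)\|\le e^{-3aN}+2e^{-N^2/(4\delta)}\le Ce^{-c\tau},\qquad t\ge T .$$
We apply \eqref{damp1} on $[T,t]$ and use \eqref{choice}. This gives
$$\|w^{-1}S(t)E_N\|_{L^2\to L^2}\le Ce^{-c\tau},\qquad t\ge2T .$$
The three factors are symmetric for the pairing $(\cdot,\cdot)$, so the transpose $E_NS(t)w^{-1}$ obeys the same bound. In other words,
\begin{equation}\label{low}
\|E_NS(t)f\|\le Ce^{-c\tau}\|f\|_\delta,\qquad t\ge2T .
\end{equation}

\noindent\textbf{Step 2: The whole solution is small at time $3T$.} Now let $y(t)=S(t)f$. By \eqref{contr}, $\|\mathbf 1_{|v|\ge R}\,y\|\le e^{-\delta\tau}\|f\|_\delta$. We apply \eqref{damp1} without weight on $[2T,3T]$. Together with \eqref{choice} and \eqref{low}, it gives \eqref{3T}.

\medskip
\noindent\textbf{Step 3: Conclusion.} For $t\ge1$, apply \eqref{damp2} without weight on $[0,t]$, this time with $R^2=t^\alpha$. Then $R^{\gamma+2s}t=t^\alpha$, and \eqref{contr} gives $\|S(t)f\|\le Ce^{-ct^\alpha}\|f\|_\delta$. This bound is trivial for $t\le1$. Its geometric mean with \eqref{3T}, taken at $T=t/3$, proves the case $\delta'=0$. The general case follows from \eqref{contr} and H\"older's inequality $\|u\|_{\delta'}\le\|u\|^{1-\delta'/\delta}\|u\|_\delta^{\delta'/\delta}$.
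\end{proof}

From now on we fix $\delta\in(0,\delta_0/4]$. By Proposition \ref{key} there is $c_0\in(0,a)$ such that, for $n=1,2,3,4$,
\begin{equation}\label{Theta}
\|S_\eta(t)f\|_{(n-1)\delta}\le C\Theta_\eta(t)\|f\|_{n\delta},\qquad\Theta_\eta(t):=e^{-c_0(m(\eta)t+t^\alpha)} .
\end{equation}
Our window is $\Omega=\{(\lambda,\eta)\in\CC\times[0,\infty):\Re\lambda\le c_0m(\eta)\}$.

\begin{theorem}[Existence and uniqueness for the penalized equation]\label{penalized}
Let $(\lambda,\eta)\in\Omega$ and $h\in X_\delta$. The equation $(\cL_\eta+P-\lambda)\phi=h$ has a unique solution in $D(\cL_\eta)$, namely
$$\phi=\cR(\lambda,\eta)h:=\int_0^\infty e^{\lambda t}S_\eta(t)h\ud t .$$
The operator $\cR(\lambda,\eta)$ is symmetric for $(\cdot,\cdot)$ and holomorphic in $\lambda$ for $\Re\lambda<c_0m(\eta)$. Uniformly on $\Omega$,
\begin{align}
\|\cR(\lambda,\eta)h\|_{(n-1)\delta}&\lesssim\|h\|_{n\delta},\qquad n=1,2,3,4,\label{Rb}\\
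\|\cR(\lambda,\eta)h-\cR(\lambda',\eta')h\|_\delta&\lesssim\big(|\lambda-\lambda'|+|\eta-\eta'|\big)\|h\|_{4\delta}.\label{Rlip}
\end{align}
\end{theorem}
\begin{proof}
On $\Omega$ we have $|e^{\lambda t}|\Theta_\eta(t)\le e^{-c_0t^\alpha}$. This gives the convergence of the integral, \eqref{Rb} and holomorphy. Symmetry is inherited from $S_\eta$. Next,
$$(\cL_\eta+P-\lambda)\int_0^Te^{\lambda t}S_\eta(t)h\ud t=h-e^{\lambda T}S_\eta(T)h\longrightarrow h\quad\text{as }T\to\infty,$$
and $\cL_\eta$ is closed, so $\phi$ is a solution.

If $(\cL_\eta+P-\lambda)\phi=0$, then $(\phi,g)=e^{\lambda t}(S_\eta(t)\phi,g)=e^{\lambda t}(\phi,S_\eta(t)g)$. For $g\in X_\delta$ this tends to $0$ as $t\to\infty$. Hence $\phi=0$, which proves uniqueness.

Finally, let $h\in X_{4\delta}$ and $\phi'=\cR(\lambda',\eta')h\in X_{3\delta}$. Then $v_1\phi'\in X_{2\delta}$, so $\phi'\in D(\cL_\eta)$. By uniqueness,
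$$\cR(\lambda,\eta)h-\phi'=\cR(\lambda,\eta)\big(\lambda-\lambda'-\ui(\eta-\eta')v_1\big)\phi',$$
and \eqref{Rlip} follows from \eqref{Rb}.
\end{proof}

\section{Existence of the eigen-solutions $(\lambda_j,\phi_j)$}
This section proves Theorem \ref{main}. We solve the constraint, expand the eigenvalues, estimate the rest of the semigroup, and describe the surrounding spectrum. Except in \eqref{first}, we assume $0<\eta\le\eta_0\le1$, so that $m(\eta)=\eta$. The number $\eta_0$ will be decreased finitely many times.

\subsection{Study of the constraint}
For $\psi\in\cN$ we have $(\cL_\eta+P-\lambda)\psi=(1-\lambda)\psi+\ui\eta v_1\psi$. By uniqueness in Theorem \ref{penalized},
\begin{equation}\label{first}
(1-\lambda)\cR(\lambda,\eta)\psi=\psi-\ui\eta\,\cR(\lambda,\eta)(v_1\psi),\qquad(\lambda,\eta)\in\Omega .
\end{equation}
We introduce three endomorphisms of $\cN$:
$$\mathsf G(\lambda,\eta)=P\cR(\lambda,\eta),\qquad\mathsf A=Pv_1,\qquad\mathsf B(\lambda,\eta)=Pv_1\cR(\lambda,\eta)v_1 .$$
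The constraint reads $\mathsf G\psi=\psi$. By \eqref{Rb} and \eqref{Rlip}, $\mathsf G$ and $\mathsf B$ are bounded and Lipschitz on $\Omega$.

\begin{proposition}[Constraint]\label{constraint}
For each $j$ there are $z_j=\ui\omega_j+O(\eta)$ and $\tilde\psi_j=\psi_j+O(\eta)$ in $\cN$, with $(\tilde\psi_j,\psi_j)=1$, such that $\mathsf G(\eta z_j,\eta)\tilde\psi_j=\tilde\psi_j$. The numbers $\lambda_j=\eta z_j$ are eigenvalues of $\cL_\eta$. Their eigenfunctions can be chosen so that $(\phi_j,\phi_l)=\mathbf 1_{j=l}$ and $\|\phi_j-\psi_j\|_\delta\lesssim\eta$.
\end{proposition}
\begin{proof}
Let $\psi,\psi'\in\cN$. Using \eqref{first} twice and the symmetry of $\cR$, we get
$$(1-\lambda)^2(\cR\psi,\psi')=(1-\lambda)(\psi,\psi')-\ui\eta(v_1\psi,\psi')-\eta^2(\cR v_1\psi,v_1\psi').$$
With $\lambda=\eta z$ and $\Re z\le c_0$, this becomes
\begin{equation}\label{matrix}
(1-\lambda)^2(I-\mathsf G)=\eta\,\mathsf E(z,\eta),\qquad\mathsf E(z,\eta):=\ui\mathsf A-z+\eta\big(z^2+\mathsf B(\eta z,\eta)\big).
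\end{equation}
All our operators commute with the reflections $v_2\mapsto-v_2$ and $v_3\mapsto-v_3$. Hence $\mathsf E$ is block diagonal, with blocks spanned by $\{\psi_{-1},\psi_0,\psi_1\}$, by $\psi_2$ and by $\psi_3$. Within each block, $\mathsf A$ is diagonal and its entries $\omega_l$ are at distance more than $1$ from each other.

Consider the block containing $\psi_j$. On the disc $|z-\ui\omega_j|\le c_0/2$ its determinant is holomorphic in $z$ and equals $\prod_l(\ui\omega_l-z)+O(\eta)$, where $l$ runs over the block. For small $\eta$, Rouch\'e's theorem gives exactly one zero $z_j$ in the disc, and $z_j=\ui\omega_j+O(\eta)$. Take a unit null vector of the block at $z=z_j$. The rows $l\ne j$ show that its components along these $\psi_l$ are $O(\eta)$. Normalizing its component along $\psi_j$ gives $\tilde\psi_j$.

Let $\phi_j=\cR(\lambda_j,\eta)\tilde\psi_j$. Since $\lambda_j\neq1$, \eqref{matrix} gives $P\phi_j=\tilde\psi_j$, and therefore $\cL_\eta\phi_j=\lambda_j\phi_j$. By \eqref{first} and \eqref{Rb}, $\|\phi_j-\psi_j\|_\delta\lesssim\eta$.

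If $j\neq l$ belong to different blocks, then $(\phi_j,\phi_l)=0$ by parity. If they belong to the same block, then $\lambda_j\ne\lambda_l$, and $(\phi_j,\phi_l)=0$ by the symmetry of $\cL_\eta$. Finally $(\phi_j,\phi_j)=1+O(\eta)$, and we divide $\phi_j$ by the square root of this number that is close to $1$.
\end{proof}

\subsection{Approximation of the eigenvalues}
\begin{proposition}\label{approx}
The equation $Lg_j=h_j$ has a unique solution $g_j\in D(\cL_0)$ with $Pg_j=0$. The number $\kappa_j=(g_j,h_j)$ is positive, and $\lambda_j=\ui\omega_j\eta+\kappa_j\eta^2+O(\eta^3)$.
\end{proposition}
\begin{proof}
Let $g_j=\cR(0,0)h_j$, which is real by uniqueness. For $\psi\in\cN$ we have $\cR(0,0)\psi=\psi$, hence $(g_j,\psi)=(h_j,\psi)=0$. Thus $Pg_j=0$, $Lg_j=h_j$ and $\kappa_j=\tn{g_j}^2>0$. Uniqueness follows from Theorem \ref{penalized}. Since $v_1\psi_j=\omega_j\psi_j+h_j$,
$$(\mathsf B(0,0)\psi_j,\psi_j)=\omega_j^2+\kappa_j .$$
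We pair the equation $\mathsf E(z_j,\eta)\tilde\psi_j=0$ with $\psi_j$ and use that $\mathsf B$ is Lipschitz. We obtain
$$z_j=\ui\omega_j+\eta\big(z_j^2+(\mathsf B(\lambda_j,\eta)\tilde\psi_j,\psi_j)\big)=\ui\omega_j+\eta\big(-\omega_j^2+\omega_j^2+\kappa_j+O(\eta)\big).\qedhere$$
\end{proof}

\subsection{Estimate of the remainder}
Let $\Pi_\eta f=\sum_j(f,\phi_j)\phi_j$. This is a projection, symmetric for $(\cdot,\cdot)$ and bounded from $L^2$ to $X_\delta$ uniformly in $\eta$. It commutes with $U_\eta(t)$, because $(U_\eta(t)f,\phi_j)=e^{-\lambda_jt}(f,\phi_j)$.

\begin{proposition}\label{remainder}
For $f\in X_\delta$ we have $\|U_\eta(t)(f-\Pi_\eta f)\|\lesssim\Theta_\eta(t)\|f\|_\delta$. Moreover, if $\Re\lambda\le c_0\eta$ and $(\cL_\eta-\lambda)^n\phi=0$ for some $n\ge1$, then $\phi=\Pi_\eta\phi$.
\end{proposition}
\begin{proof}
Let $u(t)=U_\eta(t)(f-\Pi_\eta f)$. Then $(u(t),\phi_j)=0$ for all $j$, so
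$$Pu=\sum_j(u,\psi_j-\phi_j)\psi_j,\qquad\|Pu\|_\delta\lesssim\eta\|u\| .$$
By \eqref{duhamel} and \eqref{Theta},
$$\|u(t)\|\le C\Theta_\eta(t)\|f\|_\delta+C\eta\int_0^t\Theta_\eta(t-t')\|u(t')\|\ud t' .$$
For $0\le t'\le t/2$, concavity gives $t^\alpha-(t-t')^\alpha\le\alpha t'^\alpha$. Since $\alpha<1$,
$$\int_0^t\Theta_\eta(t-t')\Theta_\eta(t')\ud t'\le2\Theta_\eta(t)\int_0^\infty e^{-c_0(1-\alpha)t'^\alpha}\ud t'\lesssim\Theta_\eta(t).$$
The finite quantity $Y(T)=\sup_{t\le T}\|u(t)\|/\Theta_\eta(t)$ therefore satisfies $Y(T)\le C\|f\|_\delta+C\eta Y(T)$. For $\eta_0$ small the last term is absorbed, which proves the first claim.

Suppose that the second claim fails. Applying a suitable power of $\cL_\eta-\lambda$ to $\phi-\Pi_\eta\phi$, we find $\tilde\phi\neq0$ with $\cL_\eta\tilde\phi=\lambda\tilde\phi$ and $\Pi_\eta\tilde\phi=0$. For every $f\in X_\delta$,
$$(\tilde\phi,f)=(\tilde\phi,f-\Pi_\eta f)=e^{\lambda t}\big(\tilde\phi,U_\eta(t)(f-\Pi_\eta f)\big)=O(e^{-c_0t^\alpha}).$$
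Letting $t\to\infty$ gives $\tilde\phi=0$, a contradiction.
\end{proof}

\subsection{The spectrum around the eigenvalues}
\begin{proposition}\label{embedded}
Every $\lambda$ with $0\le\Re\lambda\le c_0\eta$ is an approximate eigenvalue of $\cL_\eta$ in $L^2$.
\end{proposition}
\begin{proof}
Here $\lambda$ and $\eta$ are fixed. Let $f_n=M(\cdot-ne_2)\in X_\delta$ and $u_n=\cR(\lambda,\eta)f_n$. We have $\|f_n\|=1$, and the numbers $(u_n,\psi_j)=(f_n,\cR\psi_j)$ are bounded. Hence $(\cL_\eta-\lambda)u_n=f_n-Pu_n$ is bounded in $L^2$. It suffices to show that $\|u_n\|$ is unbounded.

Assume that it is bounded. Then $\tn{u_n}^2=\Re(f_n+\lambda u_n,\bar u_n)$ is bounded too. Along a subsequence, $u_n(\cdot+ne_2)$ converges weakly in $L^2$ to some $u$. For $g\in C_c^\infty$ and $g_n=g(\cdot-ne_2)$, \eqref{K2} gives
$$|q(u_n,g_n)|\le\tn{u_n}\,\tn{g_n}=O(n^{\frac\gamma2+s})\longrightarrow0 .$$
Testing the equation of $u_n$ with $g_n$ and passing to the limit, we find $(\ui\eta v_1-\lambda)u=M$.

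On the other hand, $\Re\lambda<a\eta$, so \eqref{CT} gives $\|e^{aD}u_n\|\le\|e^{aD}M\|/(a\eta-\Re\lambda)$. Translations in $v_2$ commute with $e^{aD}$, hence $e^{aD}u\in L^2$. Let $\hat u$ be the Fourier transform of $u$ in $v_1$. Since $|e^{\lambda k/\eta}|\le1+e^{ak}$, the function $e^{\lambda k/\eta}\hat u$ belongs to $L^2$. The equation of $u$ reads
$$-\eta\,\partial_k\big(e^{\lambda k/\eta}\hat u\big)=e^{\lambda k/\eta}\hat M .$$
A function in $L^2(\RR)$ with an integrable derivative tends to $0$ at $\pm\infty$. Thus the right side has zero integral in $k$ for almost every $(v_2,v_3)$. But this integral equals $2\pi M(-\ui\lambda/\eta,v_2,v_3)$, which never vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Item 1 is given by Propositions \ref{constraint} and \ref{approx}, and items 2 and 3 by Proposition \ref{remainder}. Item 4 follows from Proposition \ref{embedded}, since \eqref{expansion} gives $\frac12\kappa_j\eta^2\le\Re\lambda_j<c_0\eta$ for $\eta_0$ small.
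\end{proof}

\section{Exponential decay of the non-zero modes}
We now treat all frequencies, and then discuss optimality.

\subsection{Proof of Theorem \ref{main2}}
The norms $\|\cdot\|_\delta$ increase with $\delta$, so we may assume $\delta\le\delta_0/4$.

\medskip
\noindent\textbf{Step 1: Low frequencies.} For $\eta\le\eta_0$, estimate \eqref{decay} follows from \eqref{decomp} and $\Re\lambda_j\ge\frac12\kappa_j\eta^2$.

\medskip
\noindent\textbf{Step 2: High frequencies.} The projection $P$ is bounded from $L^2$ to $X_\delta$. By \eqref{duhamel} and \eqref{Theta}, the function $Y(t)=e^{c_0m(\eta)t}\|U_\eta(t)f\|$ satisfies
$$Y(t)\le C\|f\|_\delta+C_1\int_0^tY(t')\ud t' .$$
Gronwall's lemma gives $\|U_\eta(t)f\|\le Ce^{-(c_0m(\eta)-C_1)t}\|f\|_\delta$. This proves \eqref{decay} for $\eta\ge\eta_1$, where $\eta_1\ge1$ is chosen so that $c_0m(\eta_1)\ge2C_1$.

\medskip
\noindent\textbf{Step 3: Intermediate frequencies.} Let $\eta\in[\eta_0,\eta_1]$. We first check that the constraint has no non-zero solution when $\Re\lambda\le0$. If $\mathsf G(\lambda,\eta)\psi=\psi$, then $\phi=\cR(\lambda,\eta)\psi$ satisfies $P\phi=\psi$ and $\cL_\eta\phi=\lambda\phi$. By \eqref{energy},
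$$\tn{\phi-P\phi}^2=\Re\lambda\,\|\phi\|^2\le0 .$$
Hence $\phi=\psi$ and $(\ui\eta v_1-\lambda)\psi=0$, so that $\psi=0$.

By \eqref{first}, $\|\mathsf G(\lambda,\eta)\|\lesssim(1+\eta_1)/|1-\lambda|$, which is small for large $|\lambda|$. By continuity and compactness, $(I-\mathsf G)^{-1}$ is thus bounded on $\{\Re\lambda\le0\}\times[\eta_0,\eta_1]$. Since $\mathsf G$ is Lipschitz, there is $c_1\in(0,c_0m(\eta_0))$ such that $(I-\mathsf G)^{-1}$ is bounded, and holomorphic in $\lambda$, on $\{\Re\lambda<c_1\}\times[\eta_0,\eta_1]$.

Let $r(t)=PU_\eta(t)f$ and $r_0(t)=PS_\eta(t)f$, and write $\tilde r(\lambda)=\int_0^\infty e^{\lambda t}r(t)\ud t$. For $\Re\lambda<0$, \eqref{duhamel} gives
$$\tilde r(\lambda)=(I-\mathsf G(\lambda,\eta))^{-1}\tilde r_0(\lambda).$$
By \eqref{Theta}, $\|e^{c_1t}r_0\|_{L^2_t}\lesssim\|f\|_\delta$. So $\tilde r_0$ belongs to the Hardy space $H^2$ of the half-plane $\Re\lambda<c_1$, and the same is true of the right side above. The Paley--Wiener theorem and the uniqueness of Laplace transforms give $\|e^{c_1t}r\|_{L^2_t}\lesssim\|f\|_\delta$. Returning to \eqref{duhamel} and using the Cauchy--Schwarz inequality,
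$$e^{c_1t}\|U_\eta(t)f\|\lesssim\|f\|_\delta+\int_0^te^{-c_0(t-t')^\alpha}e^{c_1t'}\|r(t')\|\ud t'\lesssim\|f\|_\delta .$$
This completes the proof of \eqref{decay}.

\medskip
\noindent\textbf{Step 4: The torus.} Up to a rotation in $v$, the mode $\xi\in\mathbb Z^3\setminus\{0\}$ evolves by $U_\eta(\nu t)$ with $\eta=|\xi|/\nu\ge1$. By \eqref{decay} it decays at rate $c\nu^{\frac1{1+2s}}|\xi|^{\frac{2s}{1+2s}}\ge c\nu^{\frac1{1+2s}}$. Parseval's identity gives \eqref{torus}.\qed

\subsection{Remarks on optimality}\label{s42}
In this subsection we only assume $\gamma+2s<0$. Let $f\in C_c^\infty$ with $\|f\|=1$. For $R\ge1$, set $f_R=f(\cdot-Re_2)$ and $g(t)=e^{-\ui t\eta v_1}f_R$. If $u(t)=U_\eta(t)u_0$ with $u_0\in D(\cL_\eta)$, then
$$\frac{\mathrm d}{\mathrm dt}\|u-g\|^2=-2\cE(u,\bar u)+2\Re\cE(u,\bar g)\le\tfrac12\cE(g,\bar g).$$
We integrate, let $u_0\to f_R$ in $L^2$, and use \eqref{K2}. This gives
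$$\|U_\eta(t)f_R-g(t)\|^2\le CR^{\gamma+2s}\,t\,(1+\eta t)^{2s}.$$

Take first $R=1$ and $\eta\ge1$. Then $\|U_\eta(t)f_1\|\ge\frac12$ for $t\le c\,\eta^{-2s/(1+2s)}$. Hence the power of $\eta$ in \eqref{decay} cannot be improved at high frequency.

Next fix $\eta>0$ and let $R\to\infty$. Then $\|U_\eta(t)f_R\|\ge\frac12$ up to a time of order $R^{|\gamma+2s|/(1+2s)}$, whereas $\|f_R\|_\delta\le Ce^{2\delta R^2}$. If $\gamma<-2-6s$, this time is much larger than $R^2$. In that range, which is non-empty in case (B) when $s<\frac16$, no Gaussian weight gives exponential decay. Some lower bound on $\gamma$ is therefore needed in Theorem \ref{main2}.

\end{document}
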